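\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\ftwo}{\F_2}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\rl}{R^{lin}}
\newcommand{\rs}{R^{sim}}
\newcommand{\cJ}{\mathcal J}

\title{The $\ftwo$-Sketch Complexity of Matroid Rank Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many parities of a set $x\in\ftwo^n$ are needed to find its rank in a known matroid of rank $r$. Yaroslavtsev and Zhou showed that $O(1)$ parities suffice for $r=2$ and gave a lower bound of $\Omega(r)$ in general. We show that the worst-case answer is $n^{1-\Theta(1/r)}$ for all $r\ge3$, up to absolute constant factors. In particular, it is $\Theta(\sqrt n)$ for $r=3$, and it is linear in $n$ precisely when $r=\Omega(\log n)$. Approximation helps little: for all constants $K$ and $\gamma>0$, some matroids of constant rank need $n^{1-\gamma}$ parities even for a $K$-approximation.

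We also consider the corresponding XOR-functions. We raise the communication lower bound for approximating the rank to $\Omega(r\log(2n/r))$, for any number of rounds. Finally, adapting an index coding construction of Lubetzky and Stav, we obtain from a ternary matroid a total Boolean function whose XOR-function has an $O(\log n)$-bit simultaneous protocol, while its sketches have dimension $\Omega(n^{0.49})$. This disproves the conjecture of Kannan, Mossel, Sanyal and Yaroslavtsev that $\ftwo$-sketches are nearly optimal one-way protocols.
\end{abstract}

\section{Introduction}

A linear sketch stores a few linear measurements in place of the input. Such summaries are easy to update and to merge, which makes them a standard tool for dynamic streams and distributed data. Their theory over $\ftwo$ was developed for Boolean functions by Kannan, Mossel, Sanyal and Yaroslavtsev~\cite{KMSY18}, and for valuation functions by Yaroslavtsev and Zhou~\cite{YZ19}.

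\begin{definition}[$\ftwo$-sketching,~\cite{KMSY18,HLY19,YZ19}]
A \emph{sketch of dimension $k$} is a random pair $(A,g)$ with $A\in\ftwo^{k\times n}$ and $g\colon\ftwo^k\to\mathbb R$. Its output on $x\in\ftwo^n$ is $g(Ax)$. Let $f\colon\ftwo^n\to\mathbb R_{\ge0}$.
\begin{itemize}
\item $\rl(f)$ is the least dimension of a sketch with $\Pr[g(Ax)=f(x)]\ge2/3$ for all $x$.
\item $\bar R^{lin}_\eps(f)$ is the least dimension of a sketch with $\E[(g(Ax)-f(x))^2]\le\eps$ for all $x$.
\item A sketch \emph{$K$-approximates} $f$ if $\Pr[f(x)\le g(Ax)\le Kf(x)]\ge2/3$ for all $x$.
\end{itemize}
\end{definition}

Our subject is the rank function $\rk_M$ of a matroid $M$ on $n$ elements, where a vector is identified with its support. The main theorem of~\cite{YZ19} on matroids gives sketches of dimension $O(1)$ in rank $2$ and $O(r^2\log r)$ for graphic matroids of rank $r$. It also gives a matroid of rank $r$ for which some constant-factor approximation requires dimension, and one-way communication, $\Omega(r)$. None of these bounds involves $n$, so they leave open whether every matroid of small rank has a small sketch. We show that this fails from rank $3$ on, and we estimate
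\[
L(n,r)=\max\{\rl(\rk_M)\colon M\text{ has $n$ elements and rank at most }r\}
\]
in the whole range of parameters.

\subsection{Applications to Streaming and Distributed Computing}

In an XOR stream each update flips one coordinate of $x$. Hosseini, Lovett and Yaroslavtsev~\cite{HLY19} proved that if a Boolean function $f$ can be computed in space $S$ on all such streams of length $Cn^2$, for a suitable constant $C$, then $\rl(f)=O(S)$. Our lower bounds on $L(n,r)$ use only the two lowest bits of the rank (Lemma~\ref{lem:necessary}). They are therefore space lower bounds for arbitrary algorithms on streams of quadratic length.

In the two-player setting Alice holds $x$, Bob holds $y$, and the goal is to compute $f^+(x,y)=f(x+y)$ with public randomness and error at most $1/3$. Write $R^\to(f^+)$ for the one-way complexity, and $\rs(f^+)$ for the complexity when each player sends one message to a referee. Then $R^\to(f^+)\le\rs(f^+)\le2\rl(f)$. The main conjecture of~\cite{KMSY18}, also highlighted in~\cite{YZ19}, is that $R^\to(f^+)=\tilde\Theta(\rl(f))$ for every Boolean $f$. We show that the gap can be exponential. Gaps between linear sketches and general algorithms were known for deterministic protocols for partial XOR-functions~\cite{PS23}, for restricted turnstile streams~\cite{KP20}, and for a distributional problem about the union of two graphs~\cite{CGT26}. None of these is the setting of the conjecture.

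\subsection{Matroids, Minrank and Sketching}

Matroids represented over $\ftwo$ are easy to sketch. A folklore sketch of dimension $O(r^2)$ handles all of them (see Section~\ref{sec:separation}), and for graphic matroids the connectivity sketch of~\cite{AGM12} gives $r\log^{O(1)}r$. For general matroids we know of no improvement on~\cite{YZ19}.

Our problem turns out to be close to minimizing the rank of a matrix with a prescribed pattern, as in the study of minrank, index coding and sign rank. There, counting the subgraphs of a $K_{s,s}$-free graph is a known source of hard patterns. See~\cite{BES02,AMY16} for sign rank, including the use of projective planes, and~\cite{H18,GMNPR23} for minrank and support rank. To use this idea we must realize the patterns by the flats of a matroid of small rank (a parameter studied in~\cite{DG25}). We must also handle sketches that fail on most of the pattern, and avoid the usual logarithmic loss. On the algorithmic side, a covering bound of a similar shape to our upper bound underlies the index coding algorithm of Blasiak, Kleinberg and Lubetzky~\cite{BKL10}.

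\subsection{Our Results}

Table~\ref{table:results} summarizes the bounds. Hidden constants are absolute, except that they may depend on parameters described as fixed. Logarithms are binary.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|c|}\hline
Rank & Error & Model & Complexity & Result\\\hline
$2$ & exact & sketch & $\Theta(1)$ & \cite{YZ19}\\
$r$ & some constant factor & sketch, one-way & $\Omega(r)$ & \cite{YZ19}\\\hline
$3$ & exact & sketch & $\Theta(\sqrt n)$ & Theorem~\ref{thm:exact}\\
$r\ge3$ & exact & sketch & $n^{1-\Theta(1/r)}$ & Theorem~\ref{thm:exact}\\
$r$ & factor $K$ & sketch & $\Omega(n^{1-20\sqrt{K/r}}/r^4)$ & Theorem~\ref{thm:approx}\\
$r$ & factor $K$ & sketch & $O(n^{1-K/r})$ & Theorem~\ref{thm:approx}\\
$r$ & any constant factor & two-way & $\Omega(r\log(2n/r))$ & Theorem~\ref{thm:communication}\\\hline
\end{tabular}
\caption{Worst-case complexity of matroid rank functions on $n$ elements}\label{table:results}
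\end{table}

\paragraph{Exact sketching.} The following is our main result.

\begin{theorem}[Sketching matroid rank functions]\label{thm:exact}
There are absolute constants $c,C>0$ such that for all $n\ge r\ge3$:
\[
c\,n^{1-\frac6{r+4}}\le L(n,r)\le C\,n^{1-\frac1{r-1}}.
\]
In particular, $L(n,r)=\Omega(n)$ if and only if $r=\Omega(\log n)$. Moreover, $L(n,3)=\Theta(\sqrt n)$.
\end{theorem}

\paragraph{Approximate sketching.} For constant rank, the exponent of $n$ stays close to $1$ exactly when the rank is much larger than the approximation factor.

\begin{theorem}\label{thm:approx}
Let $1\le K\le r\le n$. Every matroid of rank at most $r$ on $n$ elements has a $K$-approximating sketch of dimension $O(n^{1-K/r})$, and some such matroid requires dimension
\[
\Omega\big(n^{1-20\sqrt{K/r}}/r^4\big).
\]
For every fixed $\eps<1/4$, some such matroid $M$ has $\bar R^{lin}_\eps(\rk_M/r)=\Omega(n^{1-O(1/\sqrt r)}/r^4)$.
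\end{theorem}

Thus rank $O(\log^2n)$ already forces dimension $\Omega(n/\log^8n)$ for any fixed factor $K$. The range $\eps<1/4$ is best possible, since the constant output $1/2$ has squared error at most $1/4$.

\paragraph{Communication.} We strengthen the communication bound of~\cite{YZ19} as well.

\begin{theorem}\label{thm:communication}
Fix $K\ge1$. For all sufficiently large $r$ and all $n\ge r$ there is a matroid $M$ of rank at most $r$ on $n$ elements such that every randomized protocol that $K$-approximates $\rk_M^+$, with any number of rounds, uses $\Omega(r\log(2n/r))$ bits.
\end{theorem}

Sketching lower bounds do not carry over to two players in general, even for matroids.

\begin{theorem}[Sketching versus communication]\label{thm:separation}
Fix an integer $t\ge2$, an odd prime $p\ge t$ and $\gamma>0$. For infinitely many $n$ there are an explicit $\F_p$-representable matroid $M$ on $n$ elements and an explicit function $f\colon\ftwo^{n+\log n}\to\{0,1\}$ such that:
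\begin{itemize}
\item both $\rl(f)$ and $\rl(\rk_M)$ are $\Omega(n^{1-1/t-\gamma})$;
\item $\rs(f^+)=O(\log^{t-1}n)$ and $\rs(\rk_M^+)=O(\log^{2t-2}n)$.
\end{itemize}
\end{theorem}

This refutes the conjecture of~\cite{KMSY18}. For $t=2$ and $p=3$ the gap is $O(\log n)$ against $n^{1/2-\gamma}$. Up to the constant in the exponent no larger gap is possible, because a $k$-bit protocol for a Boolean $f^+$ always yields a sketch of dimension $2^{O(k)}$ (Section~\ref{sec:xor}). For large $t$ the gap is polylogarithmic against nearly linear.

\paragraph{What remains open.} We do not determine the exact exponent of $L(n,r)$ for any fixed $r\ge4$. For $r=4$ it lies between $1/2$ and $2/3$. Theorem~\ref{thm:approx} leaves a gap between $K/r$ and $\sqrt{K/r}$. We do not know whether some matroid of constant rank requires polynomial two-player communication. Finally, the protocols of Theorem~\ref{thm:separation} are not streaming algorithms, so they do not settle whether sketches are optimal for XOR streams of linear length.

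\subsection{Overview and Techniques}

\paragraph{Exact sketching.} A sketch for the rank must notice a single element outside a flat $F$, even when the input is random inside $F$ (Section~\ref{sec:basics}). In Section~\ref{sec:lower} we show that every $K_{s,s}$-free set system consists of flats of one matroid of rank at most $3s-3$. We then thin out a dense system of this kind at random. By the sampling argument of Karger, Klein and Tarjan~\cite{KKT95}, a short sketch notices few of the deleted elements. For the upper bound (Section~\ref{sec:upper}) we split the ground set into blocks in which all proper flats are small. The blocks are found by the maximization commonly used to extract spread families, as in~\cite{ALWZ21}.

\paragraph{Approximate sketching.} To turn a rank gap of one into a large factor, we take many copies of the hard matroid and force certain unions of their flats to have low rank (Section~\ref{sec:approx}). This extends the expander construction of Balcan and Harvey~\cite{BH10}, which was also used in~\cite{YZ19}, from single elements to arbitrary matroids as building blocks.

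\paragraph{Communication.} For $x,y\in\{0,1\}^n$, the vectors $x+y$ over $\ftwo$ and $x-y$ over $\F_p$ have the same support. Two players can therefore compute in any characteristic, while an $\ftwo$-sketch cannot. Lubetzky and Stav~\cite{LS09}, building on~\cite{FW81,A98}, used a gap between characteristics to show that non-linear index codes can beat linear ones. The pair of matrices and the rank argument in Section~\ref{sec:separation} are a version of theirs. Our contribution there is the passage to total XOR-functions and randomized sketches.

\section{Basics of Sketching Matroids}\label{sec:basics}

\subsection{Flats and Separation}

Subsets of the ground set $E$ are treated as vectors in $\ftwo^E$, and an element $e$ as a unit vector. A set $F$ is a \emph{flat} if $\rk(F\cup\{e\})>\rk(F)$ for all $e\notin F$. In that case $\rk(x+e)=\rk(x)+1$ for all $x\subseteq F$ and $e\notin F$. The \emph{closure} of a set is the smallest flat containing it. We write $M|Q$ for the restriction of $M$ to $Q$; its flats are the sets $F\cap Q$, where $F$ is a flat of $M$. The \emph{truncation} of $M$ to rank $j$ has rank function $\min(\rk_M,j)$, and it retains all flats of rank less than $j$. A ground set can always be enlarged by adding loops.

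\begin{definition}[Separation]
A matrix $A\in\ftwo^{k\times E}$ \emph{separates} $x$ from a set $F$ if $Ax\ne Az$ for all $z\subseteq F$, that is, if $Ax$ is outside the span of the columns indexed by $F$.
\end{definition}

Note that a subset of $F$ is never separated from $F$.

\begin{lemma}\label{lem:necessary}
If $\rl(\rk_M\bmod4)\le k$, and in particular if $\rl(\rk_M)\le k$, then there is a random matrix with $O(k)$ rows that, for every flat $F$ and every $e\notin F$, separates $e$ from $F$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Reduce the error to $1/8$ by a constant number of repetitions. Consider an outcome $(A,g)$ with $Ae=Az$ for some $z\subseteq F$. For $x\subseteq F$, the inputs $x$ and $x+z+e$ have the same sketch, and so do $x+z$ and $x+e$. If all four answers were correct, then modulo $4$ we would have both $\rk(x)\equiv\rk(x+z)+1$ and $\rk(x+z)\equiv\rk(x)+1$, which is impossible. So $(A,g)$ errs on at least a quarter of the subsets of $F\cup\{e\}$. Such outcomes therefore have probability at most $1/2$.
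\end{proof}

\subsection{Communication Complexity of XOR-Functions}\label{sec:xor}

Write $\phi\colon\ftwo^n\to\mathbb R$ as $\sum_\alpha\hat\phi(\alpha)\chi_\alpha$, where $\chi_\alpha(z)=(-1)^{\alpha\cdot z}$, and let $\|\hat\phi\|_1=\sum_\alpha|\hat\phi(\alpha)|$. We regard the output bit of a protocol as part of its transcript. The following standard fact is proved in Appendix~\ref{app:missing}.

\begin{fact}\label{fact:spectral}
Consider a public-coin protocol with $k$ bits of communication and output in $\{-1,1\}$. Let $\phi(z)$ be its expected output on $(x,x+z)$ for uniform $x$. Then $\|\hat\phi\|_1\le2^k$.
\end{fact}

Fourier $\ell_1$-sampling gives $\bar R^{lin}_\eps(\phi)=O(\|\hat\phi\|_1^2/\eps)$~\cite{YZ19}. If the protocol computes a Boolean $f^+$, then $|\phi|\ge1/3$ and the sign of $\phi$ determines $f$. Hence $\rl(f)=O(4^k)$, as claimed in the introduction.

\section{Exact Sketching of Matroid Rank Functions}

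In this section we prove Theorem~\ref{thm:exact}, starting with the lower bounds.

\subsection{Lower Bound}\label{sec:lower}

Call a list of sets \emph{$s$-free} if no $s$ elements lie together in $s$ members of the list. Let $z(n,s)$ be the largest total size of an $s$-free list of $n$ subsets of $[n]$. This is the Zarankiewicz number.

\begin{fact}\label{fact:z}
We have $z(n,2)=\Omega(n^{3/2})$, and $z(n,s)\ge\frac34n^{2-2/(s+1)}$ for all $n\ge1$ and $s\ge2$.
\end{fact}

Both bounds are classical; see Appendix~\ref{app:missing}. We first turn $s$-free lists into matroids.

\begin{lemma}\label{lem:flats}
Let $s\ge2$ and let $F_1,\dots,F_m\subseteq E$ be $s$-free. There is a matroid on $E$ of rank at most $3s-3$ in which every $F_i$ is a flat.
\end{lemma}

\begin{proof}
Let $d(X)=|\{i\colon X\subseteq F_i\}|$ and $\varphi(X)=|X|+d(X)$. The function $d$ is non-increasing and supermodular, so $\varphi$ is supermodular. Call $X$ \emph{heavy} if $|X|\ge s$ and $\varphi(X)\ge3s-2$. Every set of at least $3s-2$ elements is heavy. Every heavy set has $d(X)\le s-1$ and hence at least $2s-1$ elements.

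We claim that the minimal heavy sets are the circuits of a matroid. Let $C_1\ne C_2$ be two of them, let $e\in C_1\cap C_2$, and let $U=(C_1\cup C_2)\setminus\{e\}$. For the circuit elimination axiom it suffices to show that $U$ is heavy. If $|C_1\cap C_2|\le s-1$, this follows from
\[
|U|\ge2(2s-1)-(s-1)-1=3s-2.
\]
Otherwise $\varphi(C_1\cap C_2)\le3s-3$ by minimality, and so
\[
\varphi(U)\ge\varphi(C_1\cup C_2)-1\ge2(3s-2)-(3s-3)-1=3s-2.
\]
As $|U|\ge|C_1|\ge s$, the claim follows. The matroid has rank at most $3s-3$.

If $F_i$ were not a flat, some circuit $C$ would have exactly one element $e$ outside $F_i$. Then $d(C\setminus\{e\})\ge d(C)+1$ and $|C\setminus\{e\}|\ge2s-2\ge s$. So $C\setminus\{e\}$ would be heavy, contradicting minimality.
\end{proof}

\begin{proposition}\label{prop:hard}
For all $n\ge1$ and $s\ge2$ there are a matroid on $[n]$ of rank at most $3s-3$ and a nonempty list $\Pi$ of at most $n^2$ pairs $(F,e)$, with $F$ a flat and $e\notin F$, such that the following holds. For every $k$, every matrix with $k$ rows separates $e$ from $F$ for at most a $14kn/z(n,s)$ fraction of the pairs in $\Pi$.
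\end{proposition}

\begin{proof}
Take an $s$-free list $H_1,\dots,H_n$ of total size $z(n,s)$. Form $F_i\subseteq H_i$ by keeping each element with probability $1/2$, independently over all elements and all $i$. The new list is $s$-free, so Lemma~\ref{lem:flats} provides the matroid. Let $\Pi$ list the pairs $(F_i,e)$ with $e\in H_i\setminus F_i$. By symmetry, $|\Pi|\ge z(n,s)/2$ with probability at least $1/2$.

Fix a matrix $A$ with $k\ge1$ rows, and let $Y_A$ be the number of pairs that it separates. For a given $i$, reveal the choices for the elements of $H_i$ one at a time. Call an element \emph{new} if its column is outside the span of the columns of the elements of $H_i$ kept so far. Let $Y_i$ and $D_i$ count the new elements that are discarded and kept, respectively. Each new element multiplies the running value of $(3/2)^{Y_i}2^{-D_i}$ by $3/2$ or by $1/2$ with equal probability. Thus the final value has expectation $1$. Since $D_i\le k$, we get $\E[(3/2)^{Y_i}]\le2^k$.

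An element of $H_i$ that is separated from $F_i$ must have been new and discarded. Hence $Y_A\le\sum_iY_i$, and by independence $\E[(3/2)^{Y_A}]\le2^{kn}$. Summing over all matrices:
\[
\E\Big[\sum_{k\ge1}\ \sum_{A\in\ftwo^{k\times n}}2^{-(2n+2)k}(3/2)^{Y_A}\Big]\le\sum_{k\ge1}4^{-k}=\frac13.
\]
With probability at least $2/3$ the double sum is at most $1$. Fix an outcome for which this holds and also $|\Pi|\ge z(n,s)/2$. Then every $A$ with $k$ rows has $Y_A\le(2n+2)k/\log(3/2)\le7kn$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}, lower bounds]
Suppose the matroid of Proposition~\ref{prop:hard} has a sketch of dimension $k$. By Lemma~\ref{lem:necessary} and averaging, some matrix with $O(k)$ rows separates at least half of the pairs in $\Pi$. Therefore
\[
L(n,3s-3)=\Omega(z(n,s)/n).
\]
Now apply Fact~\ref{fact:z}. The case $s=2$ gives $L(n,3)=\Omega(\sqrt n)$. In general take $s=\lfloor r/3\rfloor+1$, so that $3s-3\le r$ and $2/(s+1)\le6/(r+4)$.
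\end{proof}

\subsection{Upper Bound}\label{sec:upper}

Fix a matroid $M$ of rank at most $r$ on $n$ elements, where $r\ge3$.

\begin{lemma}\label{lem:partition}
For every $\lambda\ge1$ the ground set can be partitioned into blocks $Q$, with weights $\beta_Q$, so that $\sum_Q\beta_Q\le2\lambda^{1/(r-1)}n^{1-1/(r-1)}$ and every block is of one of three types:
\begin{enumerate}
\item $|Q|\le2\beta_Q$;
\item $\beta_Q\ge\lambda$ and $\rk(Q)\le2$;
\item $\beta_Q\ge\lambda$, and $M|Q$ has $2^{O(\beta_Q)}$ proper flats, each of size at most $\beta_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We remove one block at a time. Let $S$ be the set of remaining elements, $N=|S|$ and $\delta=(\lambda/N)^{1/(r-1)}$. The next block $Q$ receives weight $\beta_Q=\delta|Q|$, which is at most $\sum_{i=N-|Q|+1}^N(\lambda/i)^{1/(r-1)}$. So the total weight is at most
\[
\sum_{i=1}^n(\lambda/i)^{1/(r-1)}\le2\lambda^{1/(r-1)}n^{1-1/(r-1)}.
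\]
If $\delta\ge1/2$, take $Q=S$, which is of type 1. Otherwise choose $Q\subseteq S$ to maximize $|Q|\,\delta^{\max(\rk(Q),2)}$, and put $j=\max(\rk(Q),2)$. Comparing $Q$ with $S$ gives
\[
|Q|\ge N\delta^{r-j}=\lambda\delta^{1-j},
\]
and so $\beta_Q\ge\lambda$. If $j=2$, the block is of type 2.

Suppose $j\ge3$. A proper flat $X$ of $M|Q$ has rank at most $j-1$. Maximality gives $|X|\delta^{j-1}\le|Q|\delta^j$, that is, $|X|\le\beta_Q$. There are at most $(|Q|+1)^{j-1}$ proper flats. The bound $|Q|\ge\delta^{1-j}$ implies both $j-1\le\log|Q|$ and $|Q|\le\delta^2|Q|^2=\beta_Q^2$. So the number of proper flats is $2^{O(\log^2\beta_Q)}$, and the block is of type 3.
\end{proof}

\begin{lemma}\label{lem:block}
For every block $Q$ and integer $h\ge1$ there is a random matrix $A_Q$ with $O(\beta_Q+h)$ rows with the following property. For every flat $F$ of $M|Q$ and every $x\subseteq Q$ with $x\not\subseteq F$, it separates $x$ from $F$ with probability at least $1-2^{-h}$. For any set $Q$ of rank at most $2$, $O(h)$ rows suffice.
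\end{lemma}

\begin{proof}
For type 1 use the identity matrix. For type 3 use a uniformly random matrix with $\lceil\beta_Q\rceil+h$ rows, and take a union bound over the at most $2^{\beta_Q}$ subsets of $F$.

Let $\rk(Q)\le2$. For each parallel class $P$ of $M|Q$ choose independent uniform matrices $B_P\in\ftwo^{(h+1)\times P}$ and $C_P\in\ftwo^{(2h+2)\times(h+1)}$. Set $A_Qx=\sum_PC_PB_P(x\cap P)$. The proper flat $F$ consists of the loops and at most one class $P'$. The images of its subsets thus lie in a space of dimension at most $h+1$, namely the column space of $C_{P'}$, or $\{0\}$ if there is no such class. The set $x$ meets a class $P$ outside $F$, and $B_P(x\cap P)\ne0$ except with probability $2^{-h-1}$. Given this, $A_Qx$ is uniform and independent of $C_{P'}$. It then lies in the above space with probability at most $2^{-h-1}$.
\end{proof}

Taking $\lambda=h=1$ and placing the matrices $A_Q$ along a diagonal gives the following.

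\begin{corollary}[Testing a flat]\label{cor:tester}
For every $j\ge2$ and every matroid of rank at most $j$ on $n$ elements, there is a random matrix with $O(n^{1-1/(j-1)})$ rows that, for every flat $F$ and every $x\not\subseteq F$, separates $x$ from $F$ with probability at least $1/2$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:exact}, upper bound]
We may assume that $n$ is larger than any given absolute constant.

\emph{Case $r-1>\log\log n$.} Apply Lemma~\ref{lem:partition} with $\lambda=\log n$. Then $\lambda^{1/(r-1)}\le2$, so the total weight is at most $4n^{1-1/(r-1)}$. For a block of type 1 store $x\cap Q$. Every other block has $\beta_Q\ge\log n$ and $2^{O(\beta_Q)}$ proper flats (at most $n+1$ for type 2). For such a block store $A_Q(x\cap Q)$, with $h=O(\beta_Q)$ large enough for a union bound over its flats. Except with probability $1/(3n)$, the set $x\cap Q$ is then separated from exactly those flats of $M|Q$ that do not contain it. So with probability at least $2/3$ the decoder learns the closure of $x\cap Q$ in $M|Q$ for every $Q$. The union of these closures has the same rank as $x$. The dimension is $O(\sum_Q\beta_Q)$.

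\emph{Case $r-1\le\log\log n$.} The decoder builds an independent set $I\subseteq x$ in at most $r-1$ rounds, each of which uses its own independent part of the sketch. At the start of a round $|I|\le r-2$, so the closure $F$ of $I$ is a flat of the truncation of $M$ to rank $r-1$. The round either finds an element of $D=x\setminus F$ and adds it to $I$, or finds that $D$ is empty and outputs $|I|$.

Let $U\subseteq E$ be a set chosen in advance. Apply $O(\log n)$ copies of Corollary~\ref{cor:tester} for the truncation to $x\cap U$, which is a linear function of $x$. These answer the query ``is $D\cap U$ nonempty?'' with error at most $n^{-2}$, and only the decoder needs to know $F$.

We choose the queries as in standard $\ell_0$-sampling. For each $i=1,\dots,\lceil\log n\rceil+1$, draw $O(\log n)$ sets $U$ that contain each element independently with probability $2^{-i}$. If $D\ne\emptyset$, one of them meets $D$ in exactly one element, except with probability $1/n$. Label the elements by distinct strings of $\lceil\log n\rceil$ bits. For each $U$ and each bit position, query the two parts into which that bit splits $U$. We have $|D\cap U|=1$ if and only if exactly one query of every pair is positive, and then the answers spell out the element. A round thus uses $O(\log^3n)$ queries and errs with probability $O(1/n)$.

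If $I$ reaches size $r-1$, then $\rk(x)$ is $r-1$ or $r$ according to whether $x$ lies in the closure of $I$ or not. Four copies of Corollary~\ref{cor:tester} for $M$ decide this with error at most $1/16$. The total error is below $1/3$, and the dimension is
\[
O\big(r\log^4n\cdot n^{1-1/(r-2)}\big)+O\big(n^{1-1/(r-1)}\big).
\]
The second term dominates, since $n^{1/((r-1)(r-2))}\ge2^{\log n/(\log\log n)^2}\ge\log^5n$ for large $n$.
\end{proof}

\section{Approximate Sketching of Matroid Rank Functions}\label{sec:approx}

\subsection{Amplifying the Rank Gap}

Fix positive integers $r,T,u$ and $R\ge2$, and let $\tau=\lceil r/(Ru)\rceil$. Call the elements of $[r]\times[T]$ \emph{cells}. A word $\omega^j\in[T]^r$ selects the cells $Z_j=\{(i,\omega^j_i)\colon i\in[r]\}$.

\begin{definition}[Expanding words]
A list of words $(\omega^j)_{j\in\cJ}$ \emph{expands} if $|\bigcup_{j\in J}Z_j|\ge(r-u)|J|$ for all $J\subseteq\cJ$ with $|J|\le2\tau$.
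\end{definition}

Random words expand by the usual union bound, which we defer to Appendix~\ref{app:missing}.

\begin{lemma}\label{lem:expand}
Consider $m$ random words. Suppose that whenever the letters of at most $2\tau$ of them are revealed one at a time, each letter takes any given value with conditional probability at most $2/T$. If $m\big(\frac{11r\tau}{uT}\big)^u\le\frac13$, then the words expand with positive probability.
\end{lemma}

\begin{lemma}\label{lem:glue}
Let $M_0$ be a matroid of rank at most $R$ on $E_0$, let $(\omega^j)_{j\in\cJ}$ expand, and let $F_j$ be a flat of $M_0$ for each $j\in\cJ$. There is a matroid $M$ of rank at most $r$ on $[r]\times[T]\times E_0$ such that for all $j\in\cJ$:
\[
\rk_M(Z_j\times F_j)\le2Ru,\qquad\rk_M(Z_j\times\{e\})=r\quad\text{for every }e\in E_0\setminus F_j.
\]
\end{lemma}

\begin{proof}
Let $N$ be the direct sum of one copy of $M_0$ for each cell. Put $G_j=Z_j\times F_j$ and $G_J=\bigcup_{j\in J}G_j$. Define:
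\[
h(X,J)=\rk_N(X\cup G_J)-\sum_{j\in J}\rk_N(G_j)+2Ru|J|,\qquad
\rho(X)=\min\Big(r,\ \min_{|J|\le\tau}h(X,J)\Big).
\]
Let $|J|\le2\tau$. A cell selected by $d\ge1$ members of $J$ contributes at most $R(d-1)$ to the difference $\sum_{j\in J}\rk_N(G_j)-\rk_N(G_J)$. By expansion the numbers $d-1$ add up to at most $u|J|$. Hence for every $X$:
\begin{equation}\label{eq:h}
h(X,J)\ge h(\emptyset,J)\ge Ru|J|\qquad\text{whenever }|J|\le2\tau.
\end{equation}

We check that $\rho$ is a matroid rank function. It is integral and monotone, it grows by at most $1$ when an element is added, and $\rho(\emptyset)=0$ by~\eqref{eq:h}. The inequality $\rho(X)+\rho(X')\ge\rho(X\cup X')+\rho(X\cap X')$ follows from monotonicity if $\rho(X)$ or $\rho(X')$ equals $r$. Otherwise let $J$ and $J'$ attain the two minima. Submodularity and monotonicity of $\rk_N$ give
\[
h(X,J)+h(X',J')\ge h(X\cup X',J\cup J')+h(X\cap X',J\cap J').
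\]
The last term is at least $\rho(X\cap X')$. The term before it is at least $\rho(X\cup X')$: this holds by definition if $|J\cup J'|\le\tau$, and otherwise the term is at least $Ru\tau\ge r$ by~\eqref{eq:h}. So $\rho$ is the rank function of a matroid $M$, and $\rho(G_j)\le h(G_j,\{j\})=2Ru$.

Now let $P=Z_j\times\{e\}$ with $e\notin F_j$. Since $e$ is not a loop of $M_0$, we have $h(P,\emptyset)=r$. Let $1\le|J|\le\tau$. By expansion for $J\cup\{j\}$, at most $u(|J|+1)\le2u|J|$ cells of $Z_j$ are selected by a member of $J\setminus\{j\}$. In every other cell of $Z_j$ the set $G_J$ is either empty or a copy of $F_j$, so adding $e$ raises the rank in that cell. By~\eqref{eq:h},
\[
h(P,J)\ge h(\emptyset,J)+r-2u|J|\ge r.
\]
Thus $\rho(P)=r$.
\end{proof}

\subsection{Sketching with a Large Rank Gap}

\begin{theorem}\label{thm:gap}
Let $s\ge2$ and $6s^2<r\le n$. There is a matroid of rank $r$ on $n$ elements with the following property. For every sketch of dimension $k$ with outputs in $[0,1]$, there are an input of rank at most $6s^2$ and an input of rank $r$ such that the expected output on the latter exceeds that on the former by at most $O(kr^4n^{4/s-1})$.
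\end{theorem}

\begin{proof}
Set $R=3s$, $u=s$, $T=\lceil11r^2n^{2/s}\rceil$ and $n_0=\lfloor n/(rT)\rfloor$. If $n_0=0$ then $r^4n^{4/s-1}\ge1/12$, and any matroid of rank $r$ will do. Otherwise $n_0\ge n^{1-2/s}/(24r^3)$. Let $M_0$ and $\Pi$ be given by Proposition~\ref{prop:hard} for $n_0$ and $s$.

Let $\cJ=\Pi\times[T]$, so that $|\cJ|\le n_0^2T\le n^2$. For each $\pi\in\Pi$ and $i\in[r]$ choose an independent uniform permutation $\psi_{\pi,i}$ of $[T]$, and set $\omega_i^{(\pi,a)}=\psi_{\pi,i}(a)$. Since $\tau\le r$, the conditional probabilities in Lemma~\ref{lem:expand} are at most $1/(T-2\tau)\le2/T$. Also
\[
|\cJ|\Big(\frac{11r\tau}{sT}\Big)^s\le s^{-s}\le\frac14.
\]
So we can fix the permutations in such a way that the words expand. For $j=(\pi,a)$ write $\pi=(F_j,e_j)$. Let $M$ be the matroid of Lemma~\ref{lem:glue}, padded with loops to $n$ elements. Put $G_j=Z_j\times F_j$ and $P_j=Z_j\times\{e_j\}$.

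Choose $j\in\cJ$ and then $x\subseteq G_j$ uniformly at random. The set $x$ has rank at most $6s^2$. The set $x+P_j$ contains $P_j$ and so has rank $r$. It suffices to bound the total variation distance between $Ax$ and $A(x+P_j)$ for each fixed matrix $A$ with $k$ rows.

For every $i$, the pair $(F_j,e_j)$ is uniform in $\Pi$ and independent of the letter $\omega_i^j$, because the $\psi_{\pi,i}$ are permutations. Hence the submatrix of $A$ belonging to the cell $(i,\omega_i^j)$ separates $e_j$ from $F_j$ with probability at most $14kn_0/z(n_0,s)$. By Fact~\ref{fact:z}, the probability that this happens for some $i$ is
\[
O\big(rk\,n_0^{2/(s+1)-1}\big)=O\big(kr^4n^{4/s-1}\big).
\]
If it happens for no $i$, then summing over the cells of $Z_j$ gives $AP_j=Ay$ for some $y\subseteq G_j$. Conditioned on such a $j$, the vectors $Ax$ and $A(x+P_j)=A(x+y)$ have the same distribution.
\end{proof}

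\begin{proof}[Proof of Theorem~\ref{thm:approx}]
For the upper bound let $r'=\max(2,\lceil r/K\rceil)$, compute $\min(\rk(x),r')$ exactly, and multiply by $K$. If $r'=2$ this takes dimension $O(1)$ by~\cite{YZ19}. Otherwise $r'-1<r/K$, and Theorem~\ref{thm:exact} gives dimension $O(n^{1-K/r})$.

The lower bound is trivial if $r\le24K$. Otherwise let $s=\lceil\sqrt{r/(6K)}\,\rceil-1$. Then $s\ge2$ and $6Ks^2<r$. Also $s\ge\frac12\sqrt{r/(6K)}$, so $4/s\le20\sqrt{K/r}$. Given a $K$-approximating sketch, output $1$ if its answer is at least $r$ and $0$ otherwise. The expected output is at least $2/3$ in rank $r$ and at most $1/3$ in rank at most $6s^2$. Theorem~\ref{thm:gap} gives $k=\Omega(n^{1-4/s}/r^4)$.

For squared error $\eps<1/4$, fix $K$ with $1/K<1-2\sqrt\eps$ and use the same matroid. Clipping the output to $[0,1]$ does not increase the error. The expected output is then at least $1-\sqrt\eps$ in rank $r$ and at most $1/K+\sqrt\eps$ in rank at most $6s^2$. So Theorem~\ref{thm:gap} applies again.
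\end{proof}

\section{Communication Complexity of Matroid Rank Functions}

\subsection{Two-Way Communication}

As in~\cite{BH10,YZ19}, we give each member of a large family of sets a high or a low rank at random. We then bound the correlation of these choices with every parity.

\begin{proof}[Proof of Theorem~\ref{thm:communication}]
Let $D=\lceil660K^2\rceil$. We may assume $r\le n/D^2$, since otherwise replacing $r$ by $\lfloor n/D^2\rfloor$ changes the claimed bound by a constant factor. Set $R=2$, $u=\lfloor r/(5K)\rfloor\ge r/(10K)$, $T=\lfloor n/r\rfloor\ge D^2$ and $m=\lfloor T^{u/2}/3\rfloor$. Then $\tau\le6K$ and $11r\tau/u\le D\le\sqrt T$. By Lemma~\ref{lem:expand}, applied to independent uniform words, there is an expanding list of $m$ words. Regard $Z_1,\dots,Z_m$ as vectors in $\ftwo^n$.

By Hoeffding's inequality and a union bound over the $2^n$ characters, there are signs $\sigma_j\in\{-1,1\}$ with
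\[
\Big|\sum_j\sigma_j\chi_\alpha(Z_j)\Big|\le2\sqrt{mn}\qquad\text{for all }\alpha\in\ftwo^n.
\]
Apply Lemma~\ref{lem:glue} with $M_0$ consisting of one non-loop element, taking $F_j=\emptyset$ if $\sigma_j=1$ and $F_j=E_0$ if $\sigma_j=-1$. Then $Z_j$ has rank $r$ in the first case and rank at most $4u<r/K$ in the second.

A $k$-bit protocol for $K$-approximation therefore gives, by Fact~\ref{fact:spectral}, a function $\phi$ with $\|\hat\phi\|_1\le2^{k+1}$ and $\sigma_j\phi(Z_j)\ge1/3$ for all $j$. Hence
\[
m/3\le\sum_j\sigma_j\phi(Z_j)\le2^{k+1}\cdot2\sqrt{mn},
\]
and $k\ge\frac u4\log T-\frac12\log n-O(1)$. Since $\log n\le(1+\log r)\log(2n/r)$, this is $\Omega(r\log(2n/r))$ once $r$ is large enough in terms of $K$.
\end{proof}

\subsection{Separating Communication from Sketching}\label{sec:separation}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Let $\Sigma$ be an alphabet of size $2^{\lceil1/\gamma\rceil}$, let $q\ge2$ be a power of two, and let $w=tq-1$. The ground set is $E=\Sigma^w$, so $n=|\Sigma|^w$ is a power of two. For $u,v\in E$ let $a(u,v)$ be the number of positions in which $u$ and $v$ agree. Define two $E\times E$ matrices, over $\ftwo$ and $\F_p$ respectively:
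\[
B(u,v)=\binom{a(u,v)}{q-1}\bmod2,\qquad W(u,v)=\prod_{j=1}^{t-1}\big(a(u,v)-jq+1\big)\bmod p.
\]
By Lucas's theorem, $B(u,v)=1$ exactly when $a(u,v)=jq-1$ for some $j\in[t]$. The case $j=t$ means $u=v$. Also $W(u,u)=(t-1)!\,q^{t-1}\ne0$ in $\F_p$. Setting $F_u=\{v\colon W(u,v)=0\}$, we obtain:
\begin{equation}\label{eq:pattern}
u\notin F_u,\qquad B(u,u)=1,\qquad B(u,v)=0\text{ for all }v\notin F_u\cup\{u\}.
\end{equation}

The matrix $B$ is the sum, over all sets $I$ of $q-1$ positions, of the indicator matrix of $u_I=v_I$. So its rank is at most $2^w|\Sigma|^{q-1}\le n^{\gamma+1/t}$. Each factor of $W$ has rank at most $|\Sigma|w+1$, and matrix rank is submultiplicative under entrywise products. So $W$ has rank $d=O(\log^{t-1}n)$. Write $W(u,v)=\langle c_u,b_v\rangle$ with $c_u,b_v\in\F_p^d$.

Let $M$ be the matroid of the vectors $b_v$. Each $F_u$ is a flat of $M$. Name the elements of $E$ by the vectors in $\ftwo^{\log n}$, and define $f\colon\ftwo^E\times\ftwo^{\log n}\to\{0,1\}$ by
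\[
f(x,u)=1\iff x\subseteq F_u.
\]

\emph{Protocols.} The players share independent uniform $\lambda_v\in\F_p$ for $v\in E$. Alice sends $\sum_{v\in x}\lambda_vb_v$ and Bob sends $\sum_{v\in y}\lambda_vb_v$, using $O(d)$ bits. The difference of the messages is
\[
\Delta=\sum_{v\in x+y}\pm\lambda_vb_v,
\]
a uniform vector in $V=\operatorname{span}\{b_v\colon v\in x+y\}$. For $f^+$ the players also send their last $\log n$ input bits, from which the referee learns $u$. The value $\langle c_u,\Delta\rangle$ is zero if $x+y\subseteq F_u$, and is uniform in $\F_p$ otherwise. So the error is at most $1/p\le1/3$.

For $\rk_M^+$ the players send $d+2$ independent copies of their messages. By a union bound over the hyperplanes of $V$, the differences fail to span $V$ with probability at most $p^d\cdot p^{-d-2}\le1/4$. So the referee learns $\dim V=\rk_M(x+y)$ from $O(d^2)$ bits. (For a matroid represented over $\ftwo$, the same messages form the folklore linear sketch.)

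\emph{Sketches.} Suppose that a matrix $A\in\ftwo^{k\times E}$, with columns $A_v$, separates $u$ from $F_u$ for all $u$ in a set $U$. For each $u\in U$ choose a linear functional $\ell_u$ on $\ftwo^k$ with $\ell_u(A_u)=1$ and $\ell_u(A_v)=0$ for all $v\in F_u$. The $U\times U$ matrix $(\ell_u(A_v))$ has rank at most $k$. By~\eqref{eq:pattern}, its entrywise product with the $U\times U$ submatrix of $B$ is the identity. Hence
\begin{equation}\label{eq:few}
|U|\le k\,n^{\gamma+1/t}.
\end{equation}
By Lemma~\ref{lem:necessary} and averaging, some matrix with $O(\rl(\rk_M))$ rows has $|U|\ge n/2$. This proves the bound for $\rk_M$.

Now take a sketch for $f$, and let $A$ consist of its columns indexed by $E$. Fix $u$ and an outcome in which $A_u=Az$ for some $z\subseteq F_u$. For all $x\subseteq F_u$, the inputs $(x,u)$ and $(x+z+\{u\},u)$ have the same sketch and different values of $f$. So this outcome errs on at least half of the inputs $(x',u)$ with $x'\subseteq F_u\cup\{u\}$. It follows that $A$ separates $u$ from $F_u$ with probability at least $1/3$. Some outcome therefore has $|U|\ge n/3$, and~\eqref{eq:few} gives $\rl(f)\ge\frac13n^{1-1/t-\gamma}$.
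\end{proof}

\appendix
\section{Missing Proofs}\label{app:missing}

\begin{proof}[Proof of Fact~\ref{fact:spectral}]
By convexity we may fix the public coins. The protocol then partitions the inputs into at most $2^k$ rectangles $X\times Y$, each with a fixed output. One rectangle contributes $\pm\E_x[1_X(x)1_Y(x+z)]$ to $\phi(z)$. The Fourier coefficients of this contribution are $\pm\widehat{1_X}(\alpha)\widehat{1_Y}(\alpha)$. By Cauchy--Schwarz and Parseval, their absolute values sum to at most $1$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:z}]
For $s=2$ use the lines of a projective plane of prime order with $\Theta(n)$, and at most $n$, points. In general, put each element in each set independently with probability $\theta=n^{-2/(s+1)}$. The expected number of choices of $s$ elements and $s$ sets containing all of them is at most $n^{2s}\theta^{s^2}/(s!)^2=n^2\theta/(s!)^2\le n^2\theta/4$. Removing one incidence from each such configuration leaves an $s$-free list of expected total size at least $\frac34n^2\theta$.
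\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Fix a set of $b\le2\tau$ words and reveal their $rb$ letters one at a time. Each letter repeats an earlier letter in the same position with conditional probability at most $4\tau/T$. If the set violates expansion, then at least $ub$ letters are repeats. This has probability at most
\[
\binom{rb}{ub}\Big(\frac{4\tau}T\Big)^{ub}\le\Big(\frac{11r\tau}{uT}\Big)^{ub}.
\]
There are at most $m^b$ sets of $b$ words, so the total failure probability is at most $\sum_{b\ge1}3^{-b}=1/2$.
\end{proof}

\end{document}
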